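\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vn}{VN}
\DeclareMathOperator{\pf}{PF}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\nph}{\varphi}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cb}{\mathrm{cb}}

\begin{document}

\title[Closable multipliers and approximation properties]{Closable multipliers and approximation properties of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shulman, Todorov and Turowska proved that, if a second countable locally compact group $G$ has a certain approximation property (A), then a function $\psi$ is a closable multiplier on $C_r^*(G)$ exactly when $\psi(ts^{-1})$ is a closable Schur multiplier. We prove this for all locally compact groups, and show that each of the two closed graphs generates the other. We then show that (A) can fail, and that the closure of the first operator need not be the restriction of the closure of the second. One counterexample is a finitely generated group whose reduced C*-algebra has an element outside the closed span of its Fourier support. Others come from a characterisation: $G$ has the approximation property of Haagerup and Kraus if and only if $G\times SU(2)\times\bb T$ has (A), if and only if the Fourier algebra of this product satisfies Ditkin's condition at infinity. For $G=SL_n(\bb R)$, $n\geq 4$, we obtain a function $u\in A(G)$ outside the closure of $uA(G)$, answering a question that goes back to Eymard.
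\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many questions about a locally compact group $G$ can be translated into questions about operators on $L^2(G)$ by passing from a function $\psi$ on $G$ to the kernel $N(\psi)(s,t)=\psi(ts^{-1})$. M. Bo\.zejko and G. Fendler \cite{bf} did this for completely bounded multipliers. For spectral synthesis, the translation originates with W. B. Arveson \cite{arveson} and was developed in \cite{f} and \cite{lt}, among other papers.

V. S. Shulman, I. G. Todorov and L. Turowska \cite{stt} added two transference theorems to this list. The first concerns sets of multiplicity; it was later extended to ideals \cite{tt} and to reduced spectral synthesis \cite{red}. The second, \cite[Theorem 6.4]{stt}, says that the multiplier $S_\psi$ on $C_r^*(G)$ is closable if and only if the Schur multiplier $S_{N(\psi)}$ is closable on the compact operators. It assumes that $G$ is second countable and has an approximation property called (A). As far as we know, this hypothesis has not been removed, and no group without (A) has been found.

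In Section \ref{s_tr}, we remove both assumptions and prove that the closed graphs of the two operators generate each other (Theorem \ref{th_graph}). The argument is short and rests on the symbolic calculus of \cite{stt}. It leads to a stronger statement, which would be the exact analogue of the bounded case: \emph{the closure of $S_\psi$ is the restriction to $C_r^*(G)$ of the closure of $S_{N(\psi)}$}. We prove this for groups with (A). The next two sections show that it is false in general; in particular, Theorem \ref{th_graph} covers groups that are out of reach of \cite[Theorem 6.4]{stt}.

In Section \ref{s_disc}, we construct a finitely generated group $G$ and an element of $C_r^*(G)$ that is not in the closed span of the group elements occurring in its Fourier series (Theorem \ref{th_disc}). The group is a wreath product over one of D. Osajda's groups \cite{osajda}. The construction starts from the ghost operators of coarse geometry \cite{hls}, \cite{willett}; the additional step is to make the Fourier coefficients vanish on the group itself. Wreath products over non-exact groups were recently used for a different purpose in \cite{dd}.

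In Section \ref{s_ap}, we determine when the product of a group with an infinite compact abelian group has (A) (Theorem \ref{th_char}). For such products, (A) turns out to be equivalent to Ditkin's condition at infinity $D_\infty$, which requires that $u\in\overline{uA(G)}$ for every $u\in A(G)$. The question whether all groups satisfy $D_\infty$ goes back to P. Eymard \cite{eymard} and is recorded as open in \cite[Remark 6.8]{andreou}. We show that $G$ has the approximation property (AP) of U. Haagerup and J. Kraus \cite{hk} if and only if $G\times SU(2)\times\bb T$ satisfies $D_\infty$. By the theorem of V. Lafforgue and M. de la Salle \cite{ls}, Eymard's question therefore has a negative answer. Characterisations of the AP by Fej\'er type theorems were given in \cite{suzuki}, \cite{cn} and \cite{andreou}, but they involve crossed products or comodules with arbitrary coefficients. To dispense with the coefficients, we use a version of P. Malliavin's construction \cite{malliavin} in infinitely many variables. We do not decide whether $D_\infty$ can fail for a discrete group.

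Finally, Section \ref{s_ww} answers the question from \cite{stt} of whether weak** closable multipliers must be bounded.

\section{Preliminaries}

\subsection{Group algebras}

Let $G$ be a locally compact group with left Haar measure $ds$, modular function $\Delta$ and left regular representation $\lambda$. We use the basic theory \cite{eymard} of the Fourier algebra $A(G)$, the Fourier--Stieltjes algebra $B(G)$ and the reduced Fourier--Stieltjes algebra $B_\lambda(G)$. We have $A(G)^*=\vn(G)$ and $C_r^*(G)^*=B_\lambda(G)$, with $\langle\lambda(f),u\rangle=\int fu$ in both cases, and $A(G)\subseteq B_\lambda(G)$ isometrically. For $a,b\in L^2(G)$ and $\check a(s)=a(s^{-1})$, the function
$$P(a\otimes b)(r)=(b\ast\check a)(r)=\int a(s)b(rs)\,ds$$
lies in $A(G)$ and has norm at most $\|a\|_2\|b\|_2$. Those with $a,b\in C_c(G)$ span a dense subspace, and one of them equals $1$ on any prescribed compact set.

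The algebras of multipliers and of completely bounded multipliers of $A(G)$ are denoted by $MA(G)$ and $M^{\cb}A(G)$; both contain $B(G)$. A multiplier $v$ acts on $\vn(G)$ by $\langle v\cdot T,u\rangle=\langle T,vu\rangle$. Since $v\cdot\lambda(f)=\lambda(vf)$, this action preserves $C_r^*(G)$. We write $[\cl E]$ for the linear span of $\cl E$.

\subsection{Closable multipliers}

Let $\cl K$ be the space of compact operators on $L^2(G)$, let $M_a$ be the operator of multiplication by $a$, and let $T_k\xi(t)=\int k(t,s)\xi(s)\,ds$ for $k\in L^2(G\times G)$. If $a,b\in C_c(G)$ and $f$ is a bounded Borel function of compact support, then
\begin{equation}\label{eq_ker}
M_b\lambda(f)M_a=T_k,\qquad k(t,s)=b(t)f(ts^{-1})a(s)\Delta(s)^{-1}.
\end{equation}
Hence $M_bTM_a\in\cl K$ for every $T\in C_r^*(G)$.

Let $\psi:G\to\bb C$ be a Borel function, $\nph=N(\psi)$ and $\hat\nph(t,s)=\psi(ts^{-1})$. Following \cite{cm} and \cite{stt}, define
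\begin{align*}
S_\psi(\lambda(f))&=\lambda(\psi f) &&\text{if } f,\ \psi f\in L^1(G),\\
S_\nph(T_k)&=T_{\hat\nph k} &&\text{if } k,\ \hat\nph k\in L^2(G\times G).
\end{align*}
Let $\cl G_\psi\subseteq C_r^*(G)\oplus C_r^*(G)$ and $\cl G_\nph\subseteq\cl K\oplus\cl K$ be the norm closures of their graphs. An operator is \emph{closable} if the closure of its graph contains no pair $(0,R)$ with $R\neq0$. All integrands below vanish off $\sigma$-compact sets, so Fubini's theorem applies without assumptions on $G$.

\subsection{Approximation properties}

The group $G$ has \emph{property} (A) \cite{stt} if some net $(u_i)\subseteq A(G)$ satisfies $u_ig\to g$ in the weak* topology for all $g\in B_\lambda(G)$. Equivalently, $u_i\cdot T\to T$ weakly for all $T\in C_r^*(G)$.

Let $Q(G)$ (resp. $Q_1(G)$) be the completion of $L^1(G)$ in the norm $\sup_v|\int fv|$, where $v$ runs over the unit ball of $M^{\cb}A(G)$ (resp. $MA(G)$). By \cite[Proposition 1.10]{dch},
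$$Q(G)^*=M^{\cb}A(G)\quad\text{and}\quad Q_1(G)^*=MA(G).$$
The group has the AP \cite{hk} if $1$ lies in the weak* closure of $A(G)$ in $M^{\cb}A(G)$. We will say that it has \emph{property} (M) if $1$ lies in the weak* closure of $A(G)$ in $MA(G)$. Since $\|f\|_Q\leq\|f\|_{Q_1}$, the AP implies (M).

\section{Closable multipliers on arbitrary groups}\label{s_tr}

\subsection{Transference of graphs}

For second countable groups, the maps in the next lemma are those of \cite[Theorem 3.8]{stt}. We give a direct construction.

\begin{lemma}\label{l_E}
For $a,b\in C_c(G)$, there is a bounded linear map $E_{a\otimes b}:\cl K\to C_r^*(G)$ such that
\begin{equation}\label{eq_E}
E_{a\otimes b}(T_k)=\lambda(f),\qquad f(r)=\int k(rs,s)a(s)b(rs)\Delta(s)\,ds.
\end{equation}
Moreover,

(i) \ $E_{a\otimes b}(M_dTM_c)=P(ac\otimes bd)\cdot T$ for $c,d\in C_c(G)$ and $T\in C_r^*(G)$;

(ii) if $0\neq X\in\cl K$, then $E_{a\otimes b}(X)\neq0$ for some $a,b\in C_c(G)$.
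\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $f\in L^1(G)$. For $u\in A(G)$,
\begin{equation}\label{eq_pair}
\int fu=\iint k(t,s)a(s)b(t)u(ts^{-1})\,ds\,dt.
\end{equation}
If $u(r)=(\lambda_r\xi,\eta)$, the right hand side equals $((T_k\otimes I)\tilde\xi,\tilde\eta)$, where $\tilde\xi(s)=a(s)\lambda_s^{-1}\xi$ and $\tilde\eta(t)=\overline{b(t)}\lambda_t^{-1}\eta$ are elements of $L^2(G;L^2(G))$. Thus $\|\lambda(f)\|\leq\|T_k\|\|a\|_2\|b\|_2$, and (\ref{eq_E}) extends to $\cl K$.

Statement (i) follows from (\ref{eq_ker}) and (\ref{eq_E}) when $T\in\lambda(C_c(G))$, and by continuity in general. For (ii), choose $a,b$ with $(Xa,\bar b)\ne0$, and $u\in A(G)$ equal to $1$ on $(\supp b)(\supp a)^{-1}$. By (\ref{eq_pair}) and continuity, $\langle E_{a\otimes b}(X),u\rangle=(Xa,\bar b)$.
\end{proof}

\begin{theorem}\label{th_graph}
Let $G$ be any locally compact group, $\psi:G\to\bb C$ be a Borel function and $\nph=N(\psi)$. With $a$ and $b$ ranging over $C_c(G)$,
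\begin{align}
\cl G_\nph&=\overline{[(M_bTM_a,\,M_bRM_a):(T,R)\in\cl G_\psi]},\label{eq_g1}\\
\cl G_\psi&=\overline{[(E_{a\otimes b}(X),\,E_{a\otimes b}(Y)):(X,Y)\in\cl G_\nph]}.\label{eq_g2}
\end{align}
The operator $S_\psi$ is closable if and only if $S_\nph$ is closable.
\end{theorem}

\begin{proof}
Let $D_0$ be the set of compactly supported Borel functions $f$ for which $f$ and $\psi f$ are bounded. By truncation and dominated convergence, the pairs $(\lambda(f),\lambda(\psi f))$, $f\in D_0$, are dense in $\cl G_\psi$. By (\ref{eq_ker}), their compressions lie in the graph of $S_\nph$. This gives the inclusion $\supseteq$ in (\ref{eq_g1}).

Let $e_n$ be the characteristic function of $\{|\psi|\leq n\}$, and let $k_n(t,s)=e_n(ts^{-1})k(t,s)$. The map $k\mapsto(T_{k_n},T_{\hat\nph k_n})$ is continuous on $L^2(G\times G)$. For $k(t,s)=b(t)a(s)$, its value is
$$(M_b\lambda(f)M_{a\Delta},\,M_b\lambda(\psi f)M_{a\Delta}),$$
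where $f\in D_0$ equals $e_n$ on $(\supp b)(\supp a)^{-1}$ and zero elsewhere. Hence all its values lie in the right hand side of (\ref{eq_g1}). If $\hat\nph k\in L^2(G\times G)$, these values converge to $(T_k,T_{\hat\nph k})$ as $n\to\infty$. Thus (\ref{eq_g1}) holds.

Replacing $k$ by $\hat\nph k$ in (\ref{eq_E}) replaces $f$ by $\psi f$. This gives the inclusion $\supseteq$ in (\ref{eq_g2}). Conversely, given $f\in D_0$, choose $a,b$ with $P(a\otimes b)=1$ on $\supp f$, and $c,d$ with $ac=a$ and $bd=b$. By Lemma \ref{l_E} (i), $E_{a\otimes b}$ sends the pair $(M_d\lambda(f)M_c,M_d\lambda(\psi f)M_c)\in\cl G_\nph$ to $(\lambda(f),\lambda(\psi f))$. Thus (\ref{eq_g2}) holds.

If $(0,R)\in\cl G_\psi$ and $R\ne0$, then $(0,M_bRM_a)$ is a non-zero element of $\cl G_\nph$ for suitable $a,b$. If $(0,Y)\in\cl G_\nph$ and $Y\neq0$, then $(0,E_{a\otimes b}(Y))$ is a non-zero element of $\cl G_\psi$ for suitable $a,b$, by Lemma \ref{l_E} (ii).
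\end{proof}

\begin{remark}\rm
Let $G$ be second countable. The remaining conditions in \cite[Theorem 6.4]{stt} say that no non-zero element of the spaces $\cl A\subseteq\cl R$, defined there, annihilates the domain of $S_\nph^*$. They too are equivalent to closability without (A). Indeed, $\cl K\subseteq\cl A$, while if $X\in\cl R$ annihilates this domain, then so do the compact operators $M_bXM_a$, $a,b\in C_c(G)$.
\end{remark}

\subsection{Restriction of closures}

In general, $C_r^*(G)$ is not contained in $\cl K$, so we define the \emph{restriction} of $\cl G_\nph$ to $C_r^*(G)$ through compressions. Let $\cl G_\nph^{\res}$ be the set of pairs $(T,R)\in C_r^*(G)\oplus C_r^*(G)$ such that
$$(M_bTM_a,\,M_bRM_a)\in\cl G_\nph\quad\text{for all }a,b\in C_c(G).$$
By (\ref{eq_g1}), $\cl G_\psi\subseteq\cl G_\nph^{\res}$.

\begin{corollary}\label{c_res}
A pair $(T,R)$ lies in $\cl G_\nph^{\res}$ if and only if $(u\cdot T,u\cdot R)\in\cl G_\psi$ for all $u\in A(G)$. If $G$ has property {\rm (A)}, then $\cl G_\psi=\cl G_\nph^{\res}$.
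\end{corollary}

\begin{proof}
Necessity follows from (\ref{eq_g2}), Lemma \ref{l_E} (i) and the density of the span of the functions $P(a\otimes b)$. Sufficiency follows from (\ref{eq_g1}), because $M_b(u\cdot T)M_a=M_bTM_a$ when $u=1$ on $(\supp b)(\supp a)^{-1}$. The last statement holds since $\cl G_\psi$ is weakly closed.
\end{proof}

Call $(T,g)\in C_r^*(G)\times B_\lambda(G)$ a \emph{singular pair} if
$$g\cdot T=0\quad\text{and}\quad\langle T,g\rangle\neq0.$$

\begin{lemma}\label{l_sing}
Suppose that $G$ has a singular pair $(T,g)$. Then

(i) \ \ $G$ does not have property {\rm (A)};

(ii) \ if $g\in A(G)$, then $g\notin\overline{gA(G)}$;

(iii) if $G$ is $\sigma$-compact, there is a continuous function $\psi$ such that $S_\psi$ is closable and $(T,0)\in\cl G_{N(\psi)}^{\res}\setminus\cl G_\psi$.
\end{lemma}

\begin{proof}
For $u\in A(G)$, we have $\langle T,ug\rangle=\langle g\cdot T,u\rangle=0$. This gives (i) and (ii).

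(iii) Choose a strictly positive $v\in A(G)$ and set $\psi=g/v$. Let $u\in A(G)\cap C_c(G)$. By the regularity of $A(G)$, there is $v'\in A(G)$ with $vv'=1$ on $\supp u$, so $u\psi=uv'g\in A(G)$. It follows that $\langle R,u\rangle=\langle X,u\psi\rangle$ for $(X,R)\in\cl G_\psi$, and hence $S_\psi$ is closable.

If $f_n\in C_c(G)$ and $\lambda(f_n)\to T$, then $\lambda(uf_n)\to u\cdot T$ and $\lambda(\psi uf_n)\to(uv'g)\cdot T=0$. Thus $(u\cdot T,0)\in\cl G_\psi$. By density, this holds for all $u\in A(G)$, and Corollary \ref{c_res} gives $(T,0)\in\cl G_{N(\psi)}^{\res}$. On the other hand, the functional $(X,R)\mapsto\langle X,g\rangle-\langle R,v\rangle$ vanishes on $\cl G_\psi$ but not at $(T,0)$.
\end{proof}

\section{A finitely generated group without property (A)}\label{s_disc}

\subsection{The group}

Osajda \cite[Theorems 1 and 4, Section 3]{osajda} proved the following. Given a sequence of finite connected graphs of bounded degree, with girth tending to infinity and with bounded ratio of diameter to girth, some subsequence embeds isometrically into the Cayley graph of a finitely generated group. We apply this to the Ramanujan graphs \cite{lps} of degree $d=18$.

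We thus fix a group $\Gamma$, a finite symmetric generating set $S\not\ni e$ and finite sets $X_m\subseteq\Gamma$ with the following property: the Cayley graph, whose edges are the pairs $\{v,vs\}$, induces on $X_m$ a $d$-regular graph, and the girths of these graphs tend to infinity. Choose an integer $q$ so large that $\varepsilon=\binom{|S|}{d}/q$ satisfies
\begin{equation}\label{eq_q}
3|S|^2\varepsilon^{1/(2d)}\leq 1/2.
\end{equation}

Let $\Omega=\bb Z_q^\Gamma$, with its Haar probability measure and the action $(\gamma y)(v)=y(\gamma^{-1}v)$. Its characters are the finitely supported functions $x:\Gamma\to\widehat{\bb Z}_q$. Set $G=\widehat\Omega\rtimes\Gamma\cong\bb Z_q\wr\Gamma$, so that $C_r^*(G)=C(\Omega)\rtimes_r\Gamma$. An element $Z$ of this algebra has a formal expansion $\sum_{s\in\Gamma}Z_s\lambda_s$ with $Z_s\in C(\Omega)$, and its Fourier coefficient at $(x,s)\in G$ is $\widehat Z(x,s)=\int Z_s\bar x$. For $y\in\Omega$, let $\pi_y$ be the representation on $\ell^2(\Gamma)$ given by the matrices
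$$\pi_y(Z)(v,w)=Z_{v^{-1}w}(v^{-1}y).$$
Then $\|Z\|=\sup_y\|\pi_y(Z)\|$. Call $x\in\widehat\Omega$ \emph{acyclic} if the Cayley graph induces a forest on $\supp x$.

\subsection{Subgraphs and cores}

Label the $d$-element subsets of $S$ by distinct elements of $\bb Z_q$, which we call \emph{active}. Let $S(z)$ be the subset with label $z$, and let $S(z)=\emptyset$ if $z$ is not active. For $y\in\Omega$, let $\Theta(y)$ be the graph on $\Gamma$ in which $v$ and $vs$ are joined when $s\in S(y(v))$ and $s^{-1}\in S(y(vs))$. Its degrees are at most $d$.

A \emph{core} of $y$ is a finite non-empty set on which $\Theta(y)$ induces a connected graph with all degrees at least $3$. For $R\in\bb N\cup\{\infty\}$, obtain $\Theta_R(y)$ from $\Theta(y)$ by deleting every edge that meets a core of cardinality at most $R$. For finite $R$, this rule is local and equivariant. Hence there is a selfadjoint $A_R\in\bb C[G]$, with $\|A_R\|\leq d$, such that $\pi_y(A_R)$ is the adjacency matrix of $\Theta_R(y)$ for every $y$.

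\begin{lemma}\label{l_sparse}
For each $y\in\Omega$, the operators $\pi_y(A_R)$ converge strongly, as $R\to\infty$, to an operator of norm at most $12$.
\end{lemma}

\begin{proof}
Each column of $\pi_y(A_R)$ is eventually equal to that of the adjacency matrix of $\Theta_\infty(y)$. Every finite subgraph of $\Theta_\infty(y)$ has a vertex of degree at most $2$. By removing such vertices one at a time, it can be oriented with all out-degrees at most $2$. Its adjacency matrix is then $W+W^*$, where $W\geq0$ entrywise, with row sums at most $2$ and column sums at most $d$. By the Schur test, its norm is at most $2\sqrt{2d}=12$.
\end{proof}

\begin{lemma}\label{l_corr}
Let $B\subseteq\Gamma$ be finite, $R<R'$ be positive integers, and $F$ be a locally constant function on $\Omega$ with $|F|\leq4$. Suppose that $F(y)=0$ unless $y$ has a core $D$ that meets $B$ and satisfies $R<|D|\leq R'$. Then there is $F'\in C(\Omega)$ such that $\|F'\|_\infty\leq4|B|2^{-R}$ and $\int F'\bar x=\int F\bar x$ for every acyclic $x$.
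\end{lemma}

\begin{proof}
List the finitely many sets $D$ that meet $B$, satisfy $R<|D|\leq R'$, and are cores of at least one element of $\Omega$. Let $F_D(y)=F(y)$ if $D$ is the first set in the list that is a core of $y$, and $F_D(y)=0$ otherwise. Then $F=\sum_DF_D$, and $F_D(y)=0$ unless $y(v)$ is active for all $v\in D$.

Let $\bb E_v$ denote averaging in the coordinate $v$, and set
$$F_D'=\sum_{\substack{C\subseteq D\\ |C|\geq|D|/(2d)}}\ \prod_{v\in D\setminus C}(1-\bb E_v)\prod_{v\in C}\bb E_v\,F_D.$$
The term indexed by $C$ is bounded by $4\cdot2^{|D\setminus C|}\varepsilon^{|C|}$. Therefore $\|F_D'\|_\infty\leq4(3\varepsilon^{1/(2d)})^{|D|}$. The same term retains exactly those Fourier coefficients of $F_D$ for which $D\setminus\supp x=C$.

Let $x$ be acyclic. The set $D$ carries a subgraph of the Cayley graph with degrees between $3$ and $d$. Of its at least $3|D|/2$ edges, at most $|D|$ lie inside $\supp x$, and at most $d\,|D\setminus\supp x|$ do not. Hence $|D\setminus\supp x|\geq|D|/(2d)$, and so $F_D$ and $F_D'$ have the same coefficient at $x$.

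Put $F'=\sum_DF_D'$. A vertex lies in at most $|S|^{2n}$ connected sets of cardinality $n$, since each of them is covered by a walk around a spanning tree. By (\ref{eq_q}), $\|F'\|_\infty\leq4|B|\sum_{n>R}2^{-n}$.
\end{proof}

\subsection{The singular pair}

\begin{theorem}\label{th_disc}
The finitely generated group $G=\bb Z_q\wr\Gamma$ has a singular pair $(T,g)$, and
$$T\notin\overline{[\lambda_h:h\in G,\ \widehat T(h)\neq0]}^{\|\cdot\|}.$$
In particular, $G$ does not have property {\rm (A)}, and $\cl G_\psi\neq\cl G_{N(\psi)}^{\res}$ for some closable multiplier $\psi$ on $G$.
\end{theorem}

\begin{proof}
Let $f:[-18,18]\to[0,1]$ be continuous, with $f=0$ on $[-12,12]$ and $f(18)=1$. Set $p_0=0$ and, for $k\geq1$, choose polynomials $p_k$ with $\|p_k-f\|_\infty\leq2^{-k}$. Let $B_k$ be the ball in $\Gamma$ with centre $e$ and radius $\deg p_k$. Choose $R_1<R_2<\cdots$ such that $4|B_k|^22^{-R_k}\leq2^{-k-1}$. The series
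$$T_0=\sum_{k=1}^\infty(p_k-p_{k-1})(A_{R_k})$$
converges in $C_r^*(G)$. Its $n$th partial sum is
$$p_n(A_{R_n})+\sum_{k<n}Z^{(k)},\qquad\text{where } Z^{(k)}=p_k(A_{R_k})-p_k(A_{R_{k+1}}).$$
By Lemma \ref{l_sparse}, $\pi_y(p_n(A_{R_n}))\to0$ strongly for every $y$. By dominated convergence, all Fourier coefficients of $p_n(A_{R_n})$ tend to zero. Thus $\widehat T_0=\sum_k\widehat{Z^{(k)}}$ pointwise on $G$.

The function $Z_s^{(k)}(y)=\pi_y(Z^{(k)})(e,s)$ is bounded by $4$ and is zero for $s\notin B_k$. It vanishes at $y$ unless $\Theta_{R_k}(y)$ and $\Theta_{R_{k+1}}(y)$ differ inside $B_k$. So Lemma \ref{l_corr} applies to it, with $B=B_k$, $R=R_k$ and $R'=R_{k+1}$. Summing over $s\in B_k$, we obtain $Y^{(k)}\in C_r^*(G)$ with $\|Y^{(k)}\|\leq2^{-k-1}$, which has the same coefficient as $Z^{(k)}$ at $(x,s)$ whenever $x$ is acyclic. Let $T=T_0-\sum_kY^{(k)}$. Then
\begin{equation}\label{eq_T}
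\|T-T_0\|\leq1/2,\qquad \widehat T(x,s)=0\ \text{ if $x$ is acyclic}.
\end{equation}

We next define $g$. Let $\Omega_m$ be the set of $y\in\Omega$ such that $S(y(v))=\{s\in S:vs\in X_m\}$ for all $v\in X_m$. This condition fixes the coordinates in $X_m$ and leaves the others free. Let $\xi_m$ be the positive unit vector in $\ell^2(\Gamma)$ that is constant on $X_m$ and zero elsewhere. Let $g_m$ be the average over $y\in\Omega_m$ of the states $Z\mapsto(\pi_y(Z)\xi_m,\xi_m)$, and let $g\in B_\lambda(G)$ be a weak* cluster point of $(g_m)$.

The average of $x(v^{-1}y)$ over $\Omega_m$ is zero unless $v\supp x\subseteq X_m$. If $x$ is not acyclic, this inclusion is impossible once the girth of $X_m$ exceeds $|\supp x|$. Hence $g(x,s)=0$ for all such $x$. By (\ref{eq_T}), $g$ and $\widehat T$ have disjoint supports, and so $g\cdot T=0$.

For $y\in\Omega_m$, no edge of $\Theta(y)$ leaves $X_m$, and $\Theta(y)$ induces on $X_m$ the given $d$-regular graph. If the girth of this graph exceeds $R$, no core of cardinality at most $R$ meets $X_m$, and therefore $\pi_y(A_R)\xi_m=18\xi_m$. It follows that $\langle p(A_R),g\rangle=p(18)$ for every polynomial $p$. Thus $\langle T_0,g\rangle=f(18)=1$, and $|\langle T,g\rangle|\geq1/2$ by (\ref{eq_T}).

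Finally, $g$ annihilates every $\lambda_h$ with $\widehat T(h)\neq0$, so $T$ is not in their closed span. The other statements follow from Lemma \ref{l_sing}.
\end{proof}

\section{Property (A) and Ditkin's condition at infinity}\label{s_ap}

Throughout this section, $K$ is an infinite compact abelian group. For a Banach space $X$, we set
$$A(K,X)=\ell^1(\widehat K,X),\qquad \pf(K,X)=c_0(\widehat K,X),$$
and denote the norms by $\|\cdot\|_A$ and $\|\cdot\|_{\pf}$. Elements are written as formal series $\sum_\chi x_\chi\chi$, and finite series are called \emph{polynomials}. For $X=\bb C$, we obtain $A(K)$ and the space $\pf(K)$ of pseudo-functions.

\subsection{A system of pseudo-functions}

The next lemma extends Malliavin's construction \cite{malliavin} to infinitely many variables. The use of Gaussian series and fourth moments follows J.-P. Kahane \cite{kahane}.

\begin{lemma}\label{l_mall}
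There exist $h_n\in A(K)$, $f_n\in\pf(K)$, $n\in\bb N$, and $\nu\in\pf(K)$, such that the constant term of $\nu$ is non-zero and
$$h_nf_l=\delta_{n,l}\,\nu,\qquad n,l\in\bb N.$$
\end{lemma}

\begin{proof}
Since $\widehat K$ is infinite, we can inductively choose characters $\chi_j$ that satisfy no non-trivial relation $\prod\chi_j^{\epsilon_j}=1$ with $\epsilon_j\in\{-1,0,1\}$. Let $\gamma_{n,j}$ be complex random variables whose real and imaginary parts are independent standard Gaussians. For a parameter $\sigma\geq1$, set
$$\theta_n=\sigma2^n\sum_{j=1}^\infty j^{-2}\,{\rm Re}(\gamma_{n,j}\chi_j).$$
Almost surely, $\theta_n\in A(K)$ for all $n$. For a finitely supported sequence $\xi=(\xi_n)$ of integers, let
$$e_\xi=\exp\Big(i\sum_n\xi_n\theta_n\Big)\in A(K),\qquad \rho(\xi)=\sigma\Big(\sum_n4^n\xi_n^2\Big)^{1/2}.$$
By Parseval's identity,
$$\|e_\xi\|_{\pf}^4\leq\sum_\chi|\widehat{e_\xi}(\chi)|^4=\iiint e_\xi(r)\overline{e_\xi(rs)}\,\overline{e_\xi(rt)}e_\xi(rst)\,dr\,ds\,dt.$$
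The expectation of the integrand is $\exp\big(-\frac12\rho(\xi)^2\sum_jj^{-4}\kappa_j(s,t)\big)$, where
$$\kappa_j(s,t)=|1-\chi_j(s)|^2|1-\chi_j(t)|^2\in[0,16].$$
Keep only the indices $j\leq J=\lfloor\rho(\xi)^{1/2}\rfloor$, and use the inequality $e^{-\kappa/2}\leq1-\kappa/32$ on $[0,16]$. The choice of the characters gives $\int\prod_{j\in I}|1-\chi_j|^2=2^{|I|}$ for every finite set $I$. Therefore
$$\bb E\|e_\xi\|_{\pf}^4\leq\iint\prod_{j\leq J}\Big(1-\frac{\kappa_j(s,t)}{32}\Big)ds\,dt=\Big(\frac78\Big)^J.$$
Thus $\rho(\xi)\,\bb E\|e_\xi\|_{\pf}\leq C\exp(-c\rho(\xi)^{1/2})$, with absolute constants $C,c>0$.

For $t\geq2$, at most $(2t+1)^{\log_2t}$ sequences $\xi$ satisfy $\rho(\xi)\leq t$. Hence $\sum_{\xi\neq0}\exp(-c\rho(\xi)^{1/2})$ is finite, and by dominated convergence it tends to zero as $\sigma\to\infty$. We can therefore fix $\sigma$ and a realisation for which
$$\sum_{\xi\neq0}\rho(\xi)\|e_\xi\|_{\pf}<1.$$
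Since $\rho(\xi)\geq\max\{1,|\xi_l|\}$ for $\xi\neq0$, the series
$$\nu=\sum_\xi e_\xi\quad\text{and}\quad f_l=-\sum_\xi\xi_le_\xi$$
converge absolutely in $\pf(K)$, and $\|\nu-1\|_{\pf}<1$. Shifting the index $\xi_n$, we see that $e^{i\theta_n}f_l=f_l+\delta_{n,l}\nu$. It remains to set $h_n=e^{i\theta_n}-1$.
\end{proof}

\subsection{A factorisation theorem}

Let $X$ and $Y$ be Banach spaces, and $X\hat\otimes Y$ be their Banach space projective tensor product. Multiplication of series defines a contractive bilinear map
$$\odot:A(K,X)\times\pf(K,Y)\to\pf(K,X\hat\otimes Y).$$
If $x,y$ are polynomials, $h\in A(K)$ and $f\in\pf(K)$, then $(hx)\odot(fy)=(hf)(x\odot y)$. For a polynomial $w$ with coefficients in the algebraic tensor product $X\otimes Y$, define a seminorm by
$$\|w\|_f=\inf\Big\{\sum_{k=1}^r\|x_k\|_A\|fy_k\|_{\pf}: w=\sum_{k=1}^rx_k\odot y_k\Big\},$$
where $x_k$ and $y_k$ are polynomials. Note that $\|(hf)w\|_{\pf}\leq\|h\|_A\|w\|_f$.

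\begin{lemma}\label{l_step}
Let $w$ be such a polynomial, $f,f'\in\pf(K)$, $c>\|w\|_f$ and $\delta>0$. There exist polynomials $x$ and $y$ with
$$\|x\|_A\|fy\|_{\pf}\leq2c\quad\text{and}\quad\|w-x\odot y\|_{f'}<\delta.$$
\end{lemma}

\begin{proof}
After rescaling, we can write $w=\sum_{k=1}^rx_k\odot y_k$ with $\sum_k\|x_k\|_A\leq c$ and $\|fy_k\|_{\pf}\leq1$. Fix $M\in\bb N$, set $n=rM$, and let $\alpha\mapsto k(\alpha)$ be an $M$-to-one map from $\{1,\dots,n\}$ onto $\{1,\dots,r\}$. Choose a finite set $V=V^{-1}\subseteq\widehat K$ outside which all coefficients of all $fy_k$ and $f'y_k$ have norm at most $n^{-2}$.

Choose characters $\chi_1,\dots,\chi_n$ so that the sets $\chi_\alpha V$ are pairwise disjoint, and so are the sets $\chi_\alpha\bar\chi_\beta V$ with $\alpha>\beta$. This can be done inductively, as each new character has only to avoid a finite set. Taking inverses, we see that the sets $\bar\chi_\alpha V$ are disjoint, and that each character lies in at most two of the sets $\chi_\alpha\bar\chi_\beta V$, $\alpha\neq\beta$. Put
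$$x=\frac1M\sum_\alpha\chi_\alpha x_{k(\alpha)},\qquad y=\sum_\alpha\bar\chi_\alpha y_{k(\alpha)}.$$
Then $\|x\|_A\leq c$ and $\|fy\|_{\pf}\leq1+n^{-1}\leq2$. Moreover,
$$x\odot y-w=\sum_kx_k\odot y_k',\qquad y_k'=\frac1M\sum_{k(\alpha)=k}\ \sum_{\beta\neq\alpha}\chi_\alpha\bar\chi_\beta\,y_{k(\beta)}.$$
The double sum has at most $n^2$ terms, so
$$\|f'y_k'\|_{\pf}\leq\frac1M\Big(2\max_l\|f'y_l\|_{\pf}+1\Big).$$
The claim follows by taking $M$ large.
\end{proof}

The successive corrections in the next proof are modelled on S. Brown's factorisation technique \cite{brown}.

\begin{theorem}\label{th_fact}
Let $\nu$ be as in Lemma \ref{l_mall}. For every $\tau\in X\hat\otimes Y$, there exist $u\in A(K,X)$ and $T\in\pf(K,Y)$ such that $u\odot T=\nu\tau$.
\end{theorem}

\begin{proof}
Let $\eta_n=4^{-n}/\|h_n\|_A$. Write $\tau=\sum_{n\geq1}\tau_n$, where $\tau_n\in X\otimes Y$ and $\|\tau_n\|\|f_n\|_{\pf}<\eta_n/2$ for $n\geq2$. Starting with $w_1=\tau_1$, use Lemma \ref{l_step} to choose polynomials $x_n,y_n$ and to define $w_{n+1}$ so that
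$$\|w_n-x_n\odot y_n\|_{f_{n+1}}<\eta_{n+1}/2,\qquad w_{n+1}=w_n-x_n\odot y_n+\tau_{n+1}.$$
Then $\|w_n\|_{f_n}<\eta_n$ for $n\geq2$, and for these $n$ the lemma also allows us to require that $\|x_n\|_A\|f_ny_n\|_{\pf}\leq2\eta_n$. After rescaling, $\|h_nx_n\|_A\leq2^{-n}$ and $\|f_ny_n\|_{\pf}\leq2^{1-n}$ for $n\geq2$.

Set $u=\sum_nh_nx_n$ and $T=\sum_nf_ny_n$. Both series converge absolutely. By Lemma \ref{l_mall},
$$u\odot T=\sum_n\nu(x_n\odot y_n)=\lim_{n\to\infty}\nu(\tau_1+\dots+\tau_n-w_n).$$
Since $\|\nu w_n\|_{\pf}\leq\|h_n\|_A\|w_n\|_{f_n}\leq4^{-n}$, the limit is $\nu\tau$.
\end{proof}

\subsection{Products with compact abelian groups}

For a locally compact group $H$, the Fourier transform on $K$ gives isometric identifications
$$A(H\times K)=A(K,A(H)),\qquad C_r^*(H\times K)=\pf(K,C_r^*(H)).$$
The duals are $\ell^\infty(\widehat K,\vn(H))$ and $\ell^1(\widehat K,B_\lambda(H))$, respectively. The module action and the pairing become
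\begin{equation}\label{eq_prod}
u\cdot T=\sum_{\chi,\chi'}(u_\chi\cdot T_{\chi'})\chi\chi',\qquad\langle T,u\rangle=\sum_\chi\langle T_{\bar\chi},u_\chi\rangle.
\end{equation}

\begin{theorem}\label{th_char}
Let $H$ be a locally compact group and $K$ be an infinite compact abelian group. The following are equivalent:

(i) \ \ $H$ has property {\rm (M)};

(ii) \ $H\times K$ has property {\rm (A)};

(iii) $H\times K$ satisfies $D_\infty$;

(iv) \ $H\times K$ has no singular pair $(T,u)$ with $u\in A(H\times K)$.

\noindent If $H$ is $\sigma$-compact, they are also equivalent to

(v) \ \ $\cl G_\psi=\cl G_{N(\psi)}^{\res}$ for every Borel function $\psi$ on $H\times K$.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) Let $(v_i)\subseteq A(H)$ converge to $1$ in the weak* topology of $MA(H)$. For $T\in C_r^*(H)$ and $g\in B_\lambda(H)$, the functional $v\mapsto\langle v\cdot T,g\rangle$ on $MA(H)$ has norm at most $\|T\|\|g\|$. If $T=\lambda(f)$, it is given by $fg\in L^1(H)$; hence it always lies in $Q_1(H)$. By (\ref{eq_prod}), the functional $v\mapsto\langle(v\otimes1)\cdot T,g\rangle$ lies in $Q_1(H)$ for all $T\in C_r^*(H\times K)$ and $g\in B_\lambda(H\times K)$. Thus the net $(v_i\otimes1)$ satisfies the definition of (A).

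(i)$\Rightarrow$(iii) Fix a non-negative $f\in C_c(H)$ with integral $1$. For $x\in A(H)$ and $T\in\vn(H)$, the functional $v\mapsto\langle T,(f\ast v)x\rangle$ on $MA(H)$ has norm at most $\|T\|\|x\|$. If $x$ has compact support, the functional depends only on the restriction of $v$ to a compact set $C$. It is then continuous in the norm of $L^2(C)$, because $\|f\ast\phi\|_{A(H)}\leq\|f\|_2\|\check\phi\|_2$, and so it is given by a function in $L^1(H)$. By density, it lies in $Q_1(H)$ for every $x$. Summing over $\widehat K$ as before, we find that $((f\ast v_i)\otimes1)u\to u$ weakly for every $u\in A(H\times K)$. Hence $u\in\overline{uA(H\times K)}$.

The implication (ii)$\Rightarrow$(v) is Corollary \ref{c_res}. By Lemma \ref{l_sing}, each of (ii), (iii) and (in the $\sigma$-compact case) (v) implies (iv).

(iv)$\Rightarrow$(i) Let $X=A(H)$ and $Y=C_r^*(H)$. The first paragraph provides a contraction $\beta:X\hat\otimes Y\to Q_1(H)$ with $\langle\beta(x\otimes y),v\rangle=\langle y,vx\rangle$. Its adjoint is an isometry, by the definition of the multiplier norm, so $\beta$ is surjective.

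Suppose that $H$ does not have (M). By the Hahn--Banach theorem, some $\omega\in Q_1(H)$ annihilates $A(H)$ and satisfies $\langle\omega,1\rangle=1$. Write $\omega=\beta(\tau)$, where $\tau=\sum_kx_k\otimes y_k$. Then
$$\sum_kx_k\cdot y_k=0\quad\text{and}\quad\sum_k\langle y_k,x_k\rangle=1.$$
Theorem \ref{th_fact} gives $u\in A(H\times K)$ and $T\in C_r^*(H\times K)$ with $u\odot T=\nu\tau$. Apply the contractions $x\otimes y\mapsto x\cdot y$ and $x\otimes y\mapsto\langle y,x\rangle$ to the coefficients of this identity. By (\ref{eq_prod}), $u\cdot T=0$, while $\langle T,u\rangle$ equals the constant term of $\nu$. Thus $(T,u)$ is a singular pair.
\end{proof}

\subsection{An application: Eymard's question}

We will use two facts about multipliers. First, $v\in M^{\cb}A(G)$ if and only if $v\otimes1\in MA(G\times SU(2))$, and the two norms agree \cite[Theorem 1.6]{dch}. Second, suppose that $G=G_1G_2$, where $G_1$ is a closed amenable subgroup and $G_2$ is a compact subgroup. Then every $G_2$-bi-invariant $v\in MA(G)$ lies in $M^{\cb}A(G)$, with the same norm \cite[Proposition 1.6]{ch}.

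\begin{corollary}\label{c_ap}
For a locally compact group $G$, the following are equivalent:

(i) \ \ $G$ has the AP;

(ii) \ $G\times SU(2)\times\bb T$ has property {\rm (A)};

(iii) $G\times SU(2)\times\bb T$ satisfies $D_\infty$.

\noindent If $G=G_1G_2$ as above, the factor $SU(2)$ can be omitted.
\end{corollary}

\begin{proof}
Let $H=G\times SU(2)$ or, in the second case, $H=G$. By Theorem \ref{th_char}, it suffices to show that $G$ has the AP if and only if $H$ has (M). If $G$ has the AP, then so does $H$, since the AP is stable under extensions \cite[Theorem 1.15]{hk}; hence $H$ has (M).

Conversely, for $w\in MA(H)$, let $\Phi(w)$ be the average of $w$ over $SU(2)$ or, in the second case, its two-sided average over $G_2$. Averaging translates does not increase the multiplier norm. By the two facts above, $\Phi$ is a contraction from $MA(H)$ into $M^{\cb}A(G)$. It is weak* continuous, because $\int f\Phi(w)=\int\tilde fw$ for $f\in L^1(G)$, where $\tilde f\in L^1(H)$ is $f\otimes1$ or the two-sided average of $f$. Since $\Phi(A(H))\subseteq A(G)$ and $\Phi(1)=1$, property (M) for $H$ implies the AP for $G$.
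\end{proof}

\begin{corollary}\label{c_sl}
The group $SL_3(\bb R)\times\bb T$ satisfies none of the conditions (ii)--(v) of Theorem \ref{th_char}. If $G=SL_n(\bb R)$, $n\geq4$, then there exists $u\in A(G)$ with $u\notin\overline{uA(G)}$.
\end{corollary}

\begin{proof}
The group $H=SL_3(\bb R)$ does not have the AP \cite{ls}. The first statement follows from the Iwasawa decomposition, Corollary \ref{c_ap} and Theorem \ref{th_char}.

Suppose that $SL_n(\bb R)$ satisfies $D_\infty$ for some $n\geq4$. This condition passes to closed subgroups, since the restriction map between the Fourier algebras is surjective \cite{herz}. The embedding $(s,t)\mapsto{\rm diag}(e^ts,e^{-3t},1,\dots,1)$ then shows that $H\times\bb R$ satisfies $D_\infty$. We will deduce that $H\times\bb T$ does, which is a contradiction.

Let $\phi,\phi'\in C_c^\infty(\bb R)$ be supported in an interval of length less than $2\pi$, with $\phi\phi'=\phi$, and let the superscript $\circ$ denote $2\pi$-periodisation. The maps $u\mapsto\phi u$ from $A(\bb T)$ to $A(\bb R)$ and $w\mapsto(\phi'w)^\circ$ from $A(\bb R)$ to $A(\bb T)$ are bounded. They remain bounded after taking the product with $H$, because $A(H\times L)=A(H)\hat\otimes A(L)$ for abelian $L$. Given $u\in A(H\times\bb T)$, choose $w_j\in A(H\times\bb R)$ with $w_j\phi u\to\phi u$. Then $(\phi w_j)^\circ u\to\phi^\circ u$. Summing over a partition of unity, we obtain $u\in\overline{uA(H\times\bb T)}$.
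\end{proof}

The function $g$ in Theorem \ref{th_disc} is only shown to lie in $B_\lambda(G)$, while the proof of Theorem \ref{th_char} depends on the compact factor. Our methods thus leave the following open.

\medskip

\noindent{\bf Question.} Does every discrete group satisfy $D_\infty$? Does $SL_3(\bb R)$?

\section{Weak** closable multipliers}\label{s_ww}

Let $G$ be second countable. By \cite[Proposition 2.1 and Section 6]{stt}, the operator $S_\psi$ is \emph{weak** closable} precisely when the ideal
$$J_\psi^\lambda=\{h\in B_\lambda(G):\psi h\text{ agrees a.e. with an element of }B_\lambda(G)\}$$
is norm dense in $B_\lambda(G)$. It is asked in \cite[Section 6]{stt} whether $S_\psi$ must then be bounded.

\begin{proposition}
The answer is positive if $G$ is amenable, and negative if $G$ has a discrete free subgroup of rank two.
\end{proposition}

\begin{proof}
If $G$ is amenable, then $B_\lambda(G)=B(G)$ is unital. A dense ideal therefore contains $1$, so $\psi$ agrees almost everywhere with an element of $B(G)$.

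In the second case, let $(a_n)$ be an infinite free family in the free subgroup. The restriction of $\lambda$ to this subgroup is a multiple of its regular representation. By Leinert's inequality \cite{leinert}, $\|\sum c_n\lambda_{a_n}\|\leq C\|(c_n)\|_2$ for an absolute constant $C$. By duality,
\begin{equation}\label{eq_lein}
\sum_n|h(a_ns)|^2\leq C^2\|h\|^2,\qquad h\in B_\lambda(G),\ s\in G.
\end{equation}
Choose a non-negative $\phi\in A(G)$ with compact support $U$ and $\phi(e)=1$. The locally finite sum $\psi(s)=\sum_nn\phi(a_n^{-1}s)$ is continuous and unbounded, so $S_\psi$ is unbounded.

Let $h\in B_\lambda(G)$ and $f\in C_c(G)$. Let $h_m$ equal $h$ on $\bigcup_{n>m}a_nU(\supp f)^{-1}$ and zero elsewhere. By (\ref{eq_lein}), $\|h_m\|_2\to0$, and hence $h_m\ast f\to0$ in $A(G)$. The function $h\ast f-h_m\ast f$ vanishes on $a_nU$ for all $n>m$, so it lies in $J_\psi^\lambda$. Thus $h\ast f\in\overline{J_\psi^\lambda}$, and the functions $h\ast f$ are dense in $B_\lambda(G)$.
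\end{proof}

\end{document}
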